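\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\powser}[1]{[\![{#1}]\!]}
\newcommand{\CP}{\mathbb{CP}}
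\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Oi}{\Omega^{\infty}}
\newcommand{\Si}{\Sigma^{\infty}}

\title[Multiplicative operations and symmetric groups]{Multiplicative Operations and the Morava $E$-theory of Symmetric Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Strickland's theorem describes the Morava $E$-cohomology of a symmetric group in terms of the formal group of $E$, but only modulo the transfer ideal. We describe the whole ring. We prove that $E^0(B\Sigma_m)$ corepresents deformations of $x \mapsto x^m$ as a multiplicative, not necessarily additive, cohomology operation, and that the total power operation is the universal deformation. More generally, we classify the multiplicative operations from an even periodic Landweber exact $E_\infty$-ring to $E$-theory that do not annihilate the universal Euler class. Both results come from a theorem about arbitrary complex periodic $E_\infty$-rings $A$ and $B$: the ring $(B \otimes A^{\otimes m})^{h\Sigma_m}$ is a completed localization of the monoid ring $B[\Oi A]$. As applications, we characterize the power operations among all cohomology operations, determine the lattice formed by $E^0(B\Sigma_m)$ in class functions, and recover Strickland's description as the additive case.
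\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic $p$ the map $x \mapsto x^{p^k}$ is a ring homomorphism, and the additive power operations on Morava $E$-theory are its deformations. Let $E$ be a Morava $E$-theory of height $n$ with formal group $\G$, and let
\[
P_m \colon E^0(X) \longrightarrow E^0(B\Sigma_m) \otimes_{E^0} E^0(X)
\]
be the total power operation. It is multiplicative, and it becomes additive modulo the ideal $I_m$ of transfers from proper Young subgroups. Strickland \cite{Str98} proved that $E^0(B\Sigma_{p^k})/I_{p^k}$ classifies subgroups of order $p^k$ in $\G$, or equivalently deformations of the $k$th iterate of the Frobenius isogeny. By \cite{And95, AHS04}, the additive power operation is the universal such deformation. Much of what is known about power operations at height $n$ rests on this statement.

To our knowledge, there has been no comparable description of $E^0(B\Sigma_m)$ and $P_m$ themselves. Character theory describes both after inverting $p$ \cite{HKR00, ST97, BS17}. Rezk's congruence criterion \cite{Rez09} determines the linear dual of $E^0(B\Sigma_m)$ as part of a free algebra, but it does not say what a point of the ring is. Recently, Mehrle, Rose, and Stapleton \cite{MRS26} constructed a ring $\PD(E)(m)$ of ``integer-valued class functions'', which is the ring of functions on a scheme of formal sums of subgroups of $\G$. They proved that, under an embedding $\eta_m \colon E^0(B\Sigma_m) \to \PD(E)(m)$, the multiplicative power operations are the exponential of the additive ones:
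\begin{equation} \label{eq:exp}
\sum_{m \geq 0} \eta_m P_m(x) z^m = \exp\Big(\sum_{k \geq 1} (P_k/I_k)(x) z^k\Big).
\end{equation}
The map $\eta_m$ is not surjective once $m \geq p$. The purpose of this paper is to give a moduli interpretation of its source, and with it a universal property of $P_m$.

\bigskip

Throughout, $E$ is associated to the Honda formal group of height $n \geq 1$ over an algebraic extension $\kappa$ of $\F_{p^n}$. We write $\fm = (p,u_1,\ldots,u_{n-1})$ for the maximal ideal of $E^0$ and fix a coordinate $t$ on $\G$. A \emph{test ring} is a complete Noetherian local ring $(R,\fm_R)$ with a local homomorphism $E^0 \to R$. We write $\Alg(-,-)$ for the set of $E^0$-algebra maps.

For a torus $T = U(1)^d$, the ring $E^0(BT) = E^0\powser{t_1,\ldots,t_d}$ is the ring of functions on $\G^d$. Let $R(T) = R\powser{t_1,\ldots,t_d}$ be the ring of functions on $\G_R^d$. A homomorphism of tori is an integer matrix, and it acts on both rings through the formal group law. A \emph{multiplicative operation} over $R$ is a family of functions
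\[
N \colon E^0(BT) \longrightarrow R(T),
\]
natural in $T$, with $N(1) = 1$ and $N(xy) = N(x)N(y)$. We do not assume that $N$ is additive, linear, or continuous. The notion depends only on the formal group. An $N$ that is also additive is a homomorphism from $\G_R$ to a base change of $\G$, so multiplicative operations generalize isogenies.

\begin{theorem}[Theorem \ref{thm:moduli}] \label{thm:introA}
For every test ring $R$ and every $m \geq 0$, the assignment $\phi \mapsto \phi P_m$ is a bijection
\[
\Alg\big(E^0(B\Sigma_m), R\big) \xrightarrow{\ \cong\ }
\left\{ \begin{array}{c} \text{multiplicative operations $N$ over $R$ with} \\ N(x) \equiv x^m \bmod \fm_R \text{ for all } x \end{array} \right\}.
\]
\end{theorem}

Thus the total power operation is the universal deformation of the $m$th power map. The structure studied in \cite{MRS26} has a simple meaning in these terms. Restriction to $\Sigma_i \times \Sigma_j$ classifies the pointwise product of two operations. The transfer ideal cuts out the locus where the operation is additive, and this recovers Strickland's description. The map $\eta_m$ sends a formal sum of subgroups to the pointwise product of the associated isogenies. Over nonreduced rings there are deformations that are not such products, and these are invisible to the characters (Section \ref{sec:heightone}).

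Theorem \ref{thm:introA} is part of a classification of all multiplicative operations that do not annihilate the coordinate. Let $\cG$ be the extended Morava stabilizer group. For a finitely supported function $\mu \colon \cG \to \N$, put
\[
\Sigma_\mu = \prod_{g \in \cG} \Sigma_{\mu(g)}
\qquad \text{and} \qquad
P_\mu(x) = \boxtimes_{g \in \cG}\, P_{\mu(g)}(gx).
\]
This is a multiplicative operation over $E^0(B\Sigma_\mu)$.

\begin{theorem}[Theorem \ref{thm:classification}] \label{thm:introB}
Let $N$ be a multiplicative operation over a test ring $R$ with $N(t) \neq 0$. There is a unique $\mu$ and a unique $\phi \in \Alg(E^0(B\Sigma_\mu), R)$ such that $N = \phi P_\mu$.
\end{theorem}

In other words, the values of the partition functor $\Lambda \mapsto E^0(B\Sigma_\Lambda)$ of \cite{MRS26} are the complete local rings of the space of these operations. We draw three consequences.

\begin{itemize}[leftmargin=2em]
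\item A natural operation $\theta \colon E^0(X) \to E^0(X)$ is a power operation of weight $m$ if and only if $\theta(y^{p^r}x) - y^{mp^r}\theta(x)$ tends $\fm$-adically to zero, uniformly on tori (Theorem \ref{thm:homogeneous}). This condition makes no reference to the $E_\infty$-structure.
\item If $|\kappa| > m$, then the image of $\eta_m$ is the $E^0$-span of the coefficients of $z^m$ in \eqref{eq:exp}, as $x$ runs through the scalars $E^0$ (Theorem \ref{thm:lattice}).
\item The natural multiplicative self-maps of $E^0(-)$ with $N(t) \neq 0$ are the products of multiplicative Hecke operators composed with elements of $\cG$ (Corollary \ref{cor:hecke}).
\end{itemize}

The source of these results is a statement with no hypothesis on height. Let $A$ and $B$ be complex periodic $E_\infty$-rings, such as periodic complex cobordism, periodic singular cohomology, or $K$-theory. Let $B[\Oi A]$ be the monoid ring of the \emph{multiplicative} monoid $\Oi A$. A coordinate $\CP^\infty \to \Oi A$ carries the standard basis of $B_0(\CP^\infty)$ to elements $b_0, b_1, \ldots$ of $\pi_0 B[\Oi A]$.

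\begin{theorem}[Theorem \ref{thm:spectral}] \label{thm:introC}
The map $x \mapsto x^{\otimes m}$ induces an equivalence of $E_\infty$-rings
\[
B[\Oi A][b_m^{-1}]^{\wedge}_{(b_0,\ldots,b_{m-1})} \simeq (B \otimes A^{\otimes m})^{h\Sigma_m}.
\]
\end{theorem}

No symmetric group appears on the left. The point of the proof is that the Goodwillie tower of $\Si_+\Oi$, evaluated at $A$, is the stratification of $B[\Oi A]$ by the order of vanishing of the series $\sum b_i t^i$. When $B = E$ the strata separate. When in addition $A$ is Landweber exact, $\pi_0 E[\Oi A]$ corepresents multiplicative operations. This classifies the multiplicative operations out of any such $A$ that do not annihilate the coordinate (Theorem \ref{thm:degree} and Corollary \ref{cor:test}), and Theorems \ref{thm:introA} and \ref{thm:introB} follow from the case $A = E$.

Several earlier ideas enter the argument. The ring $\pi_0 B[\Oi A]$ is part of the Hopf ring of Ravenel and Wilson \cite{RW77}, taken with its circle product. The case $m=1$ of Theorem \ref{thm:introC} is the familiar fact that inverting $b_1$ stabilizes; see Stacey and Whitehouse \cite{SW08} for the resulting splitting at finite height. The description of unstable operations by their values on tori is due to Kashiwabara \cite{Kas94}, with an algebraic counterpart due to Vishik \cite{Vis14}. In that literature ``multiplicative'' usually refers to ring homomorphisms, as in \cite{Vis12}. The separation of the strata is an instance of Kuhn's splitting of periodically localized Goodwillie towers \cite{Kuh04}. Arone, Barthel, Heard, and Sanders \cite{ABHS} have shown that excisive approximation is a smashing localization of a functor category, which is close in spirit to Section \ref{sec:tower}.

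We note the limits of our results. For a general target $B$ we prove only the statement about ring spectra. Its translation into a moduli problem on ordinary rings is carried out only for $B = E$. We also do not classify the degenerate operations with $N(t) = 0$.

\subsection*{Organization}
Section \ref{sec:monoid} introduces the monoid ring and its action on functors, and Section \ref{sec:tower} proves Theorem \ref{thm:introC}. Section \ref{sec:tori} relates the monoid ring to operations on tori. Section \ref{sec:degree} classifies multiplicative operations out of a Landweber exact theory. Section \ref{sec:symmetric} proves Theorems \ref{thm:introA} and \ref{thm:introB}, and Section \ref{sec:power} gives the applications to power operations. Section \ref{sec:examples} contains examples.

\section{The multiplicative monoid ring} \label{sec:monoid}

In this section we define the monoid ring and make it act on the values of functors.

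A \emph{coordinate} on an $E_\infty$-ring $A$ is a class $t_A \in \widetilde{A}^0(\CP^\infty)$ whose restriction to $S^2$ is a unit in $\pi_2 A$. We call $A$ \emph{complex periodic} if it has a coordinate. Fix complex periodic $E_\infty$-rings $A$ and $B$ with coordinates $t_A$ and $t$. The module $B_*(\CP^\infty)$ is free on classes $\beta_i \in B_0(\CP^\infty)$ dual to the powers $t^i$, and $\beta_i$ comes from $\CP^i$.

\begin{definition}
Regard $\Oi A$ as an $E_\infty$-monoid under multiplication. Let
\[
\bH = B[\Oi A] = B \otimes \Si_+ \Oi A \qquad \text{and} \qquad \cH = \pi_0 \bH.
\]
For $T = U(1)^d$ and a class $x \colon BT \to \Oi A$, let
\[
[x] = \sum_{i_1,\ldots,i_d} x_*(\beta_{i_1} \otimes \cdots \otimes \beta_{i_d})\, t_1^{i_1} \cdots t_d^{i_d} \in \cH\powser{t_1,\ldots,t_d}.
\]
We write $b(t) = \sum_{i \geq 0} b_i t^i$ for $[t_A]$.
\end{definition}

The series $[x]$ is the image of $x$ under the map of multiplicative monoids $\Oi A \to \Oi \bH$. Hence it is natural in $T$, and $[1] = 1$ and $[xy] = [x][y]$.

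Let $\mathcal{U} \subset \Mod_A$ be the full subcategory on the unit. It is symmetric monoidal and has one object, with endomorphism monoid $\Oi A$. Evaluation at this object identifies $\Fun(\mathcal{U}, \Mod_B)$, under Day convolution, with $\Mod_{\bH}$. Lax symmetric monoidal functors correspond to commutative $\bH$-algebras \cite[Sections 2.2.6 and 7.1.2]{Lur}.

By restricting along $\mathcal{U} \to \Sp$, we see that \emph{for every functor $\Psi \colon \Sp \to \Mod_B$, the value $\Psi(A)$ is an $\bH$-module}. This structure is natural in $\Psi$ and compatible with limits and colimits of functors. Concretely, a map $x \colon X \to \Oi A$ gives a family of self-maps of $A$, and so a map $\Si_+ X \otimes \Psi(A) \to \Psi(A)$. For $\xi \in B_0(X)$ and $v \in \pi_*\Psi(A)$, the product $x_*(\xi) \cdot v$ is the image of $\xi \otimes v$.

We will use the functors
\[
F(Y) = B \otimes \Si_+ \Oi Y \qquad \text{and} \qquad S_m(Y) = (B \otimes Y^{\otimes m})^{h\Sigma_m}.
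\]
The module $F(A)$ is $\bH$. Since $S_m$ is lax symmetric monoidal, $C_m = S_m(A)$ is a commutative $\bH$-algebra. The $\Sigma_m$-equivariant composite
\[
\Oi Y \xrightarrow{\Delta} (\Oi Y)^m \longrightarrow \Oi(B \otimes Y^{\otimes m})
\]
defines a natural transformation $\gamma_m \colon F \to S_m$. Its value at $A$ is an $\bH$-linear map sending $1$ to $1$, so it is the unit map $\bH \to C_m$. By construction $\gamma_m[x]$ is the class $x^{\otimes m} \in C_m^0(BT)$.

\section{The Goodwillie tower} \label{sec:tower}

In this section we locate the layers and the remainders of the Goodwillie tower in terms of the elements $b_i$, and we deduce Theorem \ref{thm:introC}.

We use the following standard facts.
\begin{enumerate}[(a)]
\item A functor $\Psi \colon \Sp \to \Mod_B$ has $k$-excisive approximations $\Psi \to \Psi_{\leq k}$, which are exact in $\Psi$. The $k$th layer has the form $D_k\Psi(Y) \simeq L(Y,\ldots,Y)_{h\Sigma_k}$. Here $L$ is the multilinearization of the $k$th cross effect of $\Psi$, and it is exact in each variable. The layer $D_0\Psi$ is constant. See \cite{Goo03} or \cite[Section 6.1]{Lur}.
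\item The $k$th layer of $\Si_+\Oi$ is $Y \mapsto (Y^{\otimes k})_{h\Sigma_k}$, and the tower converges on $1$-connective spectra \cite[Section 6.2]{Kuh07}. Let $\rho_m$ be the fiber of $\Si_+\Oi \to (\Si_+\Oi)_{\leq m}$. It follows that $\rho_m(Y)$ is $(m+1)c$-connective if $Y$ is $c$-connective and $c \geq 1$. The functor $\rho_m$ preserves filtered colimits, and the fiber of $F \to F_{\leq m}$ is $B \otimes \rho_m$.
\end{enumerate}

\begin{lemma} \label{lem:multilinear}
Let $L \colon \Sp^k \to \Mod_B$ be exact in each variable and put $\Psi(Y) = L(Y,\ldots,Y)$. On $\pi_*\Psi(A)$, the element $b_k$ acts bijectively and the elements $b_i$ with $i<k$ act by zero.
\end{lemma}

\begin{proof}
If $k=0$, then $\Psi$ is constant and $b_0$ acts by the identity. Assume $k \geq 1$. The map $\CP^\infty \to \Map(A,A)$ given by $t_A$ is pointed, and $L$ is reduced in each variable. Hence the action map factors as
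\[
\Si_+\CP^\infty \otimes \Psi(A) \xrightarrow{\ \Delta\ } \Si (\CP^\infty)^{\wedge k} \otimes \Psi(A) \longrightarrow \Psi(A).
\]
The reduced diagonal sends $\beta_i$ to the sum of the classes $\beta_{i_1} \otimes \cdots \otimes \beta_{i_k}$ with all $i_j \geq 1$ and $\sum i_j = i$. This is zero for $i<k$. For $i=k$ it is $\beta_1^{\otimes k}$, which is a unit multiple of the class of the bottom cell. On the bottom cell, the second map is
\[
S^{2k} \otimes L(A,\ldots,A) \simeq L(\Sigma^2 A, \ldots, \Sigma^2 A) \longrightarrow L(A,\ldots,A).
\]
It is an equivalence because $t_A$ restricts to a unit on $S^2$.
\end{proof}

\begin{cor} \label{cor:layers}
For every $\Psi \colon \Sp \to \Mod_B$, the element $b_k$ acts invertibly on $D_k\Psi(A)$, and $D_k\Psi(A)[b_i^{-1}] = 0$ for $i<k$.
\end{cor}

\begin{proof}
Both properties of an $\bH$-module are preserved by colimits, so this follows from (a) and Lemma \ref{lem:multilinear}.
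\end{proof}

The tower need not converge at the periodic spectrum $A$. Nevertheless, the remainders can be controlled.

\begin{lemma} \label{lem:remainder}
Every element of $\pi_*(B \otimes \rho_m(A))$ is annihilated by a power of each of $b_0,\ldots,b_m$.
\end{lemma}

\begin{proof}
Let $v$ be such an element. Since $\rho_m$ preserves filtered colimits, $v$ comes from $B_*(Z)$ for some finite spectrum $Z$ and some map $Z \to \rho_m(A')$, where $A' = \tau_{\geq -c}A$. Suppose that the cells of $Z$ have dimension at most $d$.

The class $t_A^r$ factors through the diagonal $\CP^\infty \to W = (\CP^\infty)^{\wedge r}$. Consider the family of maps $A' \to A$, parametrized by $\CP^\infty$, given by multiplication by $t_A^r$. It is the composite of a family of maps $A' \to \Si W \otimes A'$ with a single map $\Si W \otimes A' \to A$. Applying $\rho_m$, we find that the action map
\[
\Si_+\CP^i \otimes Z \longrightarrow \rho_m(A)
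\]
associated to $t_A^r$ factors through $\rho_m(\Si W \otimes A')$. For $2r > c$ this spectrum is $(m+1)(2r-c)$-connective by (b). Thus the action map is null whenever
\[
2i + d < (m+1)(2r-c).
\]
For large $r$ this holds for all $i \leq mr$. Since $[t_A^r] = b(t)^r$, the coefficient of $t^i$ in $b(t)^r$ then annihilates $v$ for all $i \leq mr$.

Let $\fp \subset \cH$ be a prime containing the annihilator of $v$. Over the domain $\cH/\fp$, the series $b(t)^r$ vanishes to order greater than $mr$. So $b(t)$ vanishes to order greater than $m$. Hence $b_0,\ldots,b_m$ lie in every such $\fp$, and therefore in the radical of the annihilator.
\end{proof}

\begin{lemma} \label{lem:top}
The functor $S_m$ is $m$-excisive, and $\gamma_m$ induces an equivalence $D_mF \simeq D_mS_m$.
\end{lemma}

\begin{proof}
The functor $S_m$ is a limit of $m$-excisive functors. The second claim is clear for $m=0$, so let $m \geq 1$. The $m$th cross effect of $Y \mapsto B \otimes Y^{\otimes m}$ is
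\[
\bigoplus_{\sigma \in \Sigma_m} B \otimes Y_{\sigma(1)} \otimes \cdots \otimes Y_{\sigma(m)},
\]
with $\Sigma_m$ permuting the summands freely. Thus projection to the summand $\sigma = 1$ identifies the $m$th cross effect of $S_m$ with $B \otimes Y_1 \otimes \cdots \otimes Y_m$. The $m$th cross effect of $F$ is $B \otimes \bigotimes_i \Si\Oi Y_i$.

The component of $(y_1 + \cdots + y_m)^{\otimes m}$ in $Y_1 \otimes \cdots \otimes Y_m$ is $y_1 \otimes \cdots \otimes y_m$. So the map on cross effects induced by $\gamma_m$ is the tensor product of the counits $\Si\Oi Y_i \to Y_i$. It becomes an equivalence after multilinearization.
\end{proof}

Fix $m$ and let $\fb = (b_0,\ldots,b_{m-1})$. Recall that an $\bH$-module is $\fb$-complete if its inverse limit along multiplication by $b_i$ vanishes for each $i<m$. It is $\fb$-torsion if inverting any one of these $b_i$ annihilates it.

\begin{theorem} \label{thm:spectral}
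The map $\gamma_m$ exhibits $C_m = (B \otimes A^{\otimes m})^{h\Sigma_m}$ as the $\fb$-completion of $\bH[b_m^{-1}]$. The $\fb$-torsion part of $\bH[b_m^{-1}]$ is $B \otimes (A^{\otimes m})_{h\Sigma_m}$.
\end{theorem}

\begin{proof}
Call an $\bH$-module $M$ \emph{negligible} if the tensor product of $M[b_m^{-1}]$ with the Koszul complex on $b_0,\ldots,b_{m-1}$ is zero. Negligible modules are closed under extensions. After inverting $b_m$, a map with negligible fiber induces an equivalence on $\fb$-completions and on $\fb$-torsion parts.

By Lemma \ref{lem:remainder}, the fiber of $\bH \to F_{\leq m}(A)$ is negligible. By Corollary \ref{cor:layers}, $D_k\Psi(A)$ is negligible for every $\Psi$ and every $k<m$, since $b_k$ acts invertibly on it. By Lemma \ref{lem:top}, the fiber of $F_{\leq m} \to S_m$ is $m$-excisive and has trivial $m$th layer. It is therefore a finite extension of layers of degree less than $m$, and its value at $A$ is negligible. Hence $\gamma_m \colon \bH \to C_m$ has negligible fiber.

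By Lemma \ref{lem:multilinear}, the module $B \otimes A^{\otimes m}$ is $\fb$-complete and $b_m$ acts invertibly on it. Both properties pass to the limit $C_m$. This proves the first claim.

The map $D_mF(A) \to F_{\leq m}(A)$ also has negligible fiber. By Corollary \ref{cor:layers}, its source is $\fb$-torsion and $b_m$ acts invertibly on it. This proves the second claim.
\end{proof}

\begin{definition}
A power series in $t$ over a commutative ring has \emph{degree $m$} if the coefficient of $t^m$ is a unit and all earlier coefficients are nilpotent.
\end{definition}

\begin{cor}
Let $R$ be an $E_\infty$-$B$-algebra. Composition with $x \mapsto x^{\otimes m}$ is an equivalence between the following spaces:
\begin{enumerate}[(i)]
\item $B$-algebra maps $C_m \to R$ that send $b_0,\ldots,b_{m-1}$ to nilpotent elements;
\item maps of multiplicative $E_\infty$-monoids $N \colon \Oi A \to \Oi R$ such that $N(t_A)$ has degree $m$.
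\end{enumerate}
\end{cor}

\begin{proof}
A map as in (ii) is a $B$-algebra map $\bH \to R$ that inverts $b_m$ and makes $b_0,\ldots,b_{m-1}$ nilpotent. It makes $R$ into a $\fb$-complete $\bH[b_m^{-1}]$-algebra. So its space of extensions to the completion $C_m$ is contractible.
\end{proof}

\section{Operations on tori} \label{sec:tori}

In this section we identify the functor corepresented by $\cH$. The result is essentially due to Kashiwabara \cite{Kas94}. We include a proof because we need it without countability or continuity hypotheses.

From now on $B = E$. We assume that $A$ has even homotopy groups and is Landweber exact, so that $MU_*A$ is flat over $MU_*$. For an $E^0$-module $M$ and $T = U(1)^d$, put
\[
M(T) = \Hom_{E^0}(E_0(BT), M) = M\powser{t_1,\ldots,t_d}.
\]

\begin{definition}
Let $Y$ be a spectrum. An \emph{operation} from $Y$ to $M$ is a family of functions $\theta \colon Y^0(BT) \to M(T)$ that is natural for homomorphisms of tori. If $Y = A$ and $M$ is a commutative $E^0$-algebra, then $\theta$ is \emph{multiplicative} if it preserves products and $1$.
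\end{definition}

\begin{lemma} \label{lem:continuity}
Let $Y$ be a homotopy $MU$-module and let $\theta$ be an operation from $Y$ to $M$. Let $s_i \in MU^2(BT)$ be the Euler class of the $i$th coordinate character. If $x-y$ is divisible by $s_i^r$, then $\theta(x) \equiv \theta(y)$ modulo $t_i^r$.
\end{lemma}

\begin{proof}
Write $x = y + s_i^r w$. On $T \times U(1)^r$, let $s'_j$ and $t'_j$ be the Euler classes of the new characters. The series $\theta(y + s'_1 \cdots s'_r w) - \theta(y)$ vanishes when any one $t'_j$ is set to zero, by naturality. So it is divisible by $t'_1 \cdots t'_r$. Now restrict along the map $T \to T \times U(1)^r$ that identifies each new character with the $i$th coordinate.
\end{proof}

Hence, to compute a given coefficient of $\theta(x)$, we may replace $x$ by a polynomial in the $s_i$ with coefficients in $\pi_*Y$.

\begin{prop} \label{prop:tori}
The module $E_*(\Oi A)$ is concentrated in even degrees, and $\cH$ is flat over $E^0$. For every $E^0$-module $M$, sending $\phi$ to the operation $x \mapsto \phi[x]$ is a bijection from $\Hom_{E^0}(\cH, M)$ to the set of operations from $A$ to $M$. If $M$ is a commutative $E^0$-algebra, then algebra maps correspond to multiplicative operations.
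\end{prop}

\begin{proof}
For a spectrum $Y$, let $\cK(Y) = \colim E_0(BT)$, where the colimit is over the category of pairs $(T,x)$ with $x \in Y^0(BT)$. By definition, $\cK(Y)$ corepresents operations out of $Y$. There is a natural map $c_Y \colon \cK(Y) \to E_0(\Oi Y)$. Call $Y$ \emph{toral} if $c_Y$ is bijective and $E_*(\Oi Y)$ is even and flat. We must show that $A$ is toral.

The functor $((T,x),(T',x')) \mapsto (T \times T', (x,x'))$ is a right adjoint, and hence cofinal. This gives $\cK(Y) \otimes \cK(Y') \cong \cK(Y \times Y')$. Thus $\cK$ is a product preserving functor to cocommutative coalgebras, and toral spectra are closed under finite sums. They are also closed under retracts.

We first treat the spectra $\Sigma^{2j}MU$. Their infinite loop spaces have free homology concentrated in even degrees \cite{Wil73}. By Ravenel and Wilson \cite[Section 4]{RW77}, the modules $E_0(\Oi\Sigma^{2j}MU)$ form the free Hopf ring over $E^0[MU^*]$ on the coalgebra $E_0(\CP^\infty)$, modulo the relations
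\[
b(t_1 +_{E} t_2) = b(t_1) +_{[MU]} b(t_2).
\]
Here $b(t)$ is formed from the orientation of $MU$. The right side is the formal group law of $MU$, evaluated with the two products of the Hopf ring.

Since $\cK$ preserves products, the modules $\cK(\Sigma^{2j}MU)$ also form a Hopf ring, and $c$ is a map of Hopf rings. The generators above lift to $\cK$, because they come from the trivial torus and from $U(1)$. By Lemma \ref{lem:continuity}, their lifts generate. The relations hold in $\cK$ by the same lemma and naturality for the multiplication $U(1)^2 \to U(1)$. So $c$ has a surjective section, and $\Sigma^{2j}MU$ is toral.

Now let $Y = MU \otimes A$. By Lazard's theorem, $\pi_*Y$ is a filtered colimit of finitely generated free $MU_*$-modules on even generators. Realize this by a diagram $\{Y_\alpha\}$ over $Y$ in the homotopy category of $MU$-modules. Each $Y_\alpha$ is toral. For every finite complex $X$ we have $\colim Y_\alpha^0(X) = Y^0(X)$. Homology classes, and relations between them, are supported on finite complexes, so
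\[
\colim_\alpha E_*(\Oi Y_\alpha) = E_*(\Oi Y).
\]
This module is therefore even and flat. In the sequence
\[
\colim_\alpha \cK(Y_\alpha) \longrightarrow \cK(Y) \xrightarrow{\ c_Y\ } E_0(\Oi Y),
\]
the composite is bijective, and the first map is surjective by Lemma \ref{lem:continuity}. Thus $Y$ is toral, and so is its retract $A$.

Finally, an algebra map gives a multiplicative operation because $[xy] = [x][y]$. Conversely, suppose that $x \mapsto \phi[x]$ is multiplicative. Taking $x$ and $y$ to be pulled back from different factors of a product of tori shows that $\phi$ preserves the product of any coefficient of $[x]$ with any coefficient of $[y]$. These coefficients span $\cH$.
\end{proof}

\begin{remark} \label{rem:spaces}
Since $\cH$ is flat, $L_{K(n)}\bH$ is a completed sum of copies of $E$. Hence $E^0(\Oi A) = \Hom_{E^0}(\cH, E^0)$, and similarly for $\Oi A \times \Oi A$. So an operation from $A$ to $E^0$ extends uniquely to a natural transformation $A^0(X) \to E^0(X)$ on all spaces, and the extension of a multiplicative operation is multiplicative.
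\end{remark}

\section{Multiplicative operations of finite degree} \label{sec:degree}

In this section we combine the previous two sections to classify multiplicative operations out of $A$.

Let $\fa$ denote an ideal of the form $(p^s, u_1^s, \ldots, u_{n-1}^s)$. For an $E$-module $M$, we write $M/\fa$ for its tensor product with the corresponding Koszul complex. This construction preserves limits and colimits, and its values are $K(n)$-local. A map of $E$-modules is a $K(n)$-equivalence if and only if it is an equivalence modulo $\fa$.

The Tate construction of a finite group acting on a $K(n)$-local spectrum is $K(n)$-acyclic \cite{HS96, Kuh04}. So for every $E$-module $M$ with $\Sigma_k$-action, the norm gives an equivalence
\begin{equation} \label{eq:tate}
M_{h\Sigma_k}/\fa \simeq M^{h\Sigma_k}/\fa.
\end{equation}

\begin{prop} \label{prop:split}
The maps $\gamma_0,\ldots,\gamma_m$ induce an equivalence of $E_\infty$-rings
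\[
L_{K(n)}\big(\bH[b_m^{-1}]\big) \simeq \prod_{k \leq m} L_{K(n)}\big(C_k[b_m^{-1}]\big).
\]
\end{prop}

\begin{proof}
By \eqref{eq:tate}, the functor $S_k/\fa$ is $k$-homogeneous. By Lemma \ref{lem:top}, the map of $m$-excisive functors $F_{\leq m}/\fa \to \prod_{k \leq m} S_k/\fa$ is then an equivalence on every layer, so it is an equivalence. Evaluate at $A$, invert $b_m$, and apply Lemma \ref{lem:remainder}.
\end{proof}

We say that a multiplicative operation $N$ has degree $m$ if the series $N(t_A)$ has degree $m$. Put
\[
\cO_m(A) = \pi_0 L_{K(n)}\big((E \otimes A^{\otimes m})^{h\Sigma_m}\big).
\]

\begin{theorem} \label{thm:degree}
Let $R$ be a commutative $E^0$-algebra in which $\fm$ is nilpotent. Sending $\phi$ to the operation $x \mapsto \phi(x^{\otimes m})$ is a bijection from $\Alg(\cO_m(A), R)$ to the set of multiplicative operations of degree $m$ from $A$ to $R$.
\end{theorem}

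\begin{proof}
Choose $\fa$ with $\fa R = 0$. The homotopy of $\bH$ is even and flat, so $K(n)$-localization acts on the homotopy of $\bH[b_m^{-1}]$ by $\fm$-adic completion. As $b_m$ is already a unit in $\pi_0 C_m$, Proposition \ref{prop:split} gives a ring isomorphism
\[
\cH[b_m^{-1}]^\wedge_{\fm} \cong \cO_m(A) \times \prod_{k<m} \cO'_k,
\]
where $\cO'_k$ is an $\cO_k(A)$-algebra. In particular $b_k$ is a unit in $\cO'_k$. Reducing modulo $\fa$ gives
\begin{equation} \label{eq:factors}
(\cH/\fa)[b_m^{-1}] \cong \cO_m(A)/\fa \times \prod_{k<m} \cO'_k/\fa.
\end{equation}
By flatness, the left side is $\pi_0(\bH[b_m^{-1}]/\fa)$. Passing to the first factor, we find that
\begin{equation} \label{eq:reduction}
\cO_m(A)/\fa \cong \pi_0(C_m/\fa).
\end{equation}
Since $S_m/\fa$ is $m$-homogeneous, Corollary \ref{cor:layers} now shows that $b_0,\ldots,b_{m-1}$ are nilpotent in $\cO_m(A)/\fa$. So every $\phi$ gives an operation of degree $m$.

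Conversely, by Proposition \ref{prop:tori}, a multiplicative operation of degree $m$ is an algebra map $(\cH/\fa)[b_m^{-1}] \to R$ under which $b_0,\ldots,b_{m-1}$ become nilpotent. The decomposition \eqref{eq:factors} splits $R$ as a product. In the factor corresponding to $k<m$, the element $b_k$ is both invertible and nilpotent, so that factor is zero. Hence the map factors uniquely through $\cO_m(A)/\fa$.
\end{proof}

Over a test ring, finiteness of the degree is almost automatic. The next lemma extends the rigidity of homomorphisms of formal groups of finite height.

\begin{lemma} \label{lem:rigid}
Let $N$ be a multiplicative operation from $A$ to a test ring $R$. If $N(t_A) \equiv 0$ modulo $\fm_R$, then $N(t_A) = 0$.
\end{lemma}

\begin{proof}
Write $h(t) = \sum h_i t^i$ for $N(t_A)$, and let $\bar{N}$ be the reduction of $N$ modulo $\fm_R$. Suppose that $h_m \neq 0$ for some $m$.

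Let $x,y \in A^0(BT)$. On $T \times U(1)^{m+2}$, let $e, e_0,\ldots,e_m$ be the Euler classes in $A$-theory of the new characters. The sum
\[
\sum_{J \subseteq \{0,\ldots,m\}} (-1)^{|J|} N\Big(ex + \sum_{i \in J} e_i y\Big)
\]
vanishes on restriction to the kernel of any one of the last $m+1$ characters. So it is divisible by the product of their Euler classes in $E$-theory. Restricting to the diagonal circle in $U(1)^{m+2}$ and using multiplicativity, we get
\[
h(t) \cdot \sum_{j=0}^{m+1} (-1)^j \binom{m+1}{j} N(x+jy) \equiv 0 \pmod{t^{m+1}}.
\]
The sum does not involve $t$, so it is annihilated by $h_m$. Its coefficients therefore lie in $\fm_R$. This says that $(\tau-1)^{m+1}\bar{N} = 0$, where $\tau$ is translation by $y$. Choose $r$ with $p^r > m$. In characteristic $p$ we have $(\tau-1)^{p^r} = \tau^{p^r}-1$, so
\[
\bar{N}(x + p^r y) = \bar{N}(x).
\]

The pullback of $t_A$ along the $p$th power map of $U(1)$ is $t_A w$, where $w \equiv p$ modulo $t_A$. Write $w^r = p^r + t_A w'$. Then $\bar{N}(w)^r = \bar{N}(t_A w') = 0$, and so $\bar{N}(w) = 0$. Naturality gives
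\[
h([p](t)) = h(t)N(w),
\]
where $[p](t)$ is the $p$-series of $\G$. Let $\mathfrak{h} \subseteq R$ be the ideal generated by the $h_i$. The right side has coefficients in $\fm_R\mathfrak{h}$. Since $[p](t)$ is nonzero modulo $\fm_R$, substitution of $[p](t)$ is injective on power series with coefficients in the vector space $\mathfrak{h}/\fm_R\mathfrak{h}$. Hence $\mathfrak{h} = \fm_R\mathfrak{h}$. By Nakayama's lemma $\mathfrak{h} = 0$, a contradiction.
\end{proof}

\begin{cor} \label{cor:test}
For a test ring $R$, the multiplicative operations $N$ from $A$ to $R$ with $N(t_A) \neq 0$ are in bijection with $\coprod_{m \geq 0} \Alg(\cO_m(A), R)$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:rigid}, $N(t_A)$ is nonzero if and only if one of its coefficients is a unit. The first unit is the coefficient of $t^m$ if and only if $N$ has degree $m$ over every $R/\fm_R^j$. Apply Theorem \ref{thm:degree} and pass to the limit over $j$.
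\end{proof}

\section{The Morava $E$-theory of symmetric groups} \label{sec:symmetric}

In this section we take $A = E$ and $t_A = t$, and we determine the local structure of $\cO_m = \cO_m(E)$.

We use two classical facts. First, $E^*(B\Sigma_m)$ is even, and $E^0(B\Sigma_m)$ is a local ring with residue field $\kappa$ that is finite and free over $E^0$ \cite{HKR00}, \cite[Theorem 3.2]{Str98}. By the K\"unneth isomorphism, the same holds for products of symmetric groups. Second, the profinite group $\cG$ acts on $E$ by $E_\infty$-maps \cite{GH04}, and $\pi_*L_{K(n)}(E \otimes E)$ is the ring of continuous functions $\cG \to E_*$ \cite{DH04}. We normalize this so that evaluation at $g$ is induced by
\[
E \otimes E \xrightarrow{1 \otimes g} E \otimes E \longrightarrow E.
\]

For a finitely supported function $\mu$ from a set to $\N$, we write $|\mu|$ for the sum of its values.

\begin{prop} \label{prop:local}
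For each $\mu \colon \cG \to \N$ with $|\mu| = m$, there is an algebra map
\[
\pi_\mu \colon \cO_m/\fa \longrightarrow E^0(B\Sigma_\mu)/\fa
\]
that carries $x^{\otimes m}$ to $P_\mu(x)$. It is the localization at a set of idempotents. Every map from $\cO_m/\fa$ to a local ring factors through $\pi_\mu$ for exactly one $\mu$.
\end{prop}

\begin{proof}
For an $E_\infty$-$E$-algebra $M$, put $\Phi(M) = (M^{\otimes_E m})^{h\Sigma_m}$. Then $C_m = \Phi(E \otimes E)$. The functor $\Phi(-)/\fa$ inverts $K(n)$-equivalences, and by \eqref{eq:tate} it preserves filtered colimits. If $S$ is a finite set, then
\[
\Phi(E^S) = E^{(S^m)_{h\Sigma_m}} = \prod_{\nu \colon S \to \N,\ |\nu| = m} E^{B\Sigma_\nu}.
\]
For a class $y = (y_s)_{s \in S}$, the component of $y^{\otimes m}$ at $\nu$ is $\boxtimes_s P_{\nu(s)}(y_s)$, by the definition of the total power operation.

Let $M = L_{K(n)}(E \otimes E)$, and let $U$ run through the open normal subgroups of $\cG$. The algebras $E^{\cG/U}$ are \'etale over $E$, so maps out of them are determined by their effect on $\pi_0$, up to contractible choice. Thus the inclusion of the locally constant functions lifts to a map of $E$-algebras $\colim_U E^{\cG/U} \to M$. It is an equivalence modulo $\fa$. Using \eqref{eq:reduction} and the freeness of $E^0(B\Sigma_\nu)$, we obtain a ring isomorphism
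\begin{equation} \label{eq:colimit}
\cO_m/\fa \cong \colim_U \prod_{\nu \colon \cG/U \to \N,\ |\nu| = m} E^0(B\Sigma_\nu)/\fa.
\end{equation}

Define $\pi_\mu$ by applying $\Phi$ to the evaluation map $M \to E^{\supp \mu}$ and projecting to the factor indexed by $\mu$. Evaluation sends $1 \otimes x$ to $(gx)_g$, so $\pi_\mu$ carries $x^{\otimes m}$ to $P_\mu(x)$.

Let $\mu_U \colon \cG/U \to \N$ be the pushforward of $\mu$, and let $e_{\mu,U}$ be the idempotent of the factor indexed by $\mu_U$ in \eqref{eq:colimit}. When $U$ is small enough that $\supp\mu$ injects into $\cG/U$, the restriction of $\pi_\mu$ to the stage $U$ is the projection to this factor. Hence $\pi_\mu$ is the localization at the idempotents $e_{\mu,U}$.

A map from $\cO_m/\fa$ to a local ring selects exactly one factor $\nu_U$ at each stage, and these are compatible under pushforward. Since $\cG^m$ is profinite, there is exactly one $\mu$ with $\mu_U = \nu_U$ for all $U$.
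\end{proof}

\begin{theorem} \label{thm:classification}
For every test ring $R$, the assignment $(\mu,\phi) \mapsto \phi P_\mu$ is a bijection
\[
\coprod_{\mu} \Alg\big(E^0(B\Sigma_\mu), R\big) \xrightarrow{\ \cong\ } \{\text{multiplicative operations $N$ over $R$ with } N(t) \neq 0\},
\]
where $\mu$ runs through the finitely supported functions $\cG \to \N$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:test}, such an operation is a map $\cO_m \to R$ for a unique $m$. Each $R/\fm_R^j$ is local and is annihilated by some $\fa$. By Proposition \ref{prop:local}, the map $\cO_m \to R/\fm_R^j$ factors uniquely through $E^0(B\Sigma_\mu)$ for a unique $\mu$. By uniqueness, $\mu$ is independent of $j$ and the factorizations are compatible. Now pass to the limit.
\end{proof}

\begin{theorem} \label{thm:moduli}
For every test ring $R$, the assignment $\phi \mapsto \phi P_m$ is a bijection from $\Alg(E^0(B\Sigma_m), R)$ to the set of multiplicative operations over $R$ that reduce to $x \mapsto x^m$ modulo $\fm_R$.
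\end{theorem}

\begin{proof}
There is exactly one algebra map $E^0(B\Sigma_\mu) \to R/\fm_R$, and it factors through restriction to the trivial group. So $\phi P_\mu$ reduces to $x \mapsto \prod_g (gx)^{\mu(g)}$. By Theorem \ref{thm:classification} for the field $R/\fm_R$, these reductions are distinct for distinct $\mu$. The operation $x \mapsto x^m$ corresponds to the function supported at $1 \in \cG$ with value $m$. Any deformation of it has $N(t) \neq 0$, so the result follows from Theorem \ref{thm:classification} for $R$.
\end{proof}

We will also need the underlying statement about $\cH$. Let $\fn_m \subset \cH$ be the kernel of the map $\cH \to \kappa$ that classifies $x \mapsto x^m$.

\begin{cor} \label{cor:localring}
The map $\cH \to E^0(B\Sigma_m)$ classifying $P_m$ induces an isomorphism
\[
(\cH/\fa)_{\fn_m} \cong E^0(B\Sigma_m)/\fa.
\]
Moreover, the map $\cH \to \prod_{k \leq m} E^0(B\Sigma_k)$ is surjective.
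\end{cor}

\begin{proof}
By \eqref{eq:factors} and Proposition \ref{prop:local}, the ring $E^0(B\Sigma_m)/\fa$ is a localization of $\cH/\fa$. It is local, and its maximal ideal pulls back to $\fn_m$. This proves the first claim.

The image of $\cH$ in $E^0(B\Sigma_m)/\fa$ is an Artinian local subring, so the elements outside $\fn_m$ are already invertible in it. Hence $\cH \to E^0(B\Sigma_m)/\fa$ is surjective. The maximal ideals $\fn_k$ are distinct, so the second claim holds modulo $\fa$ by the Chinese remainder theorem. It then follows from Nakayama's lemma.
\end{proof}

\section{Power operations} \label{sec:power}

In this section we identify the additive locus, characterize the power operations, and determine the image of $\eta_m$. We will use the sum formula
\begin{equation} \label{eq:sum}
P_m(x+y) = \sum_{i+j=m} \tr_{\Sigma_i \times \Sigma_j}^{\Sigma_m}\big(P_i(x) \boxtimes P_j(y)\big).
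\end{equation}

\begin{prop} \label{prop:additive}
Let $m \geq 1$, let $R$ be a test ring, and let $\phi \in \Alg(E^0(B\Sigma_m), R)$. The operation $\phi P_m$ is additive if and only if $\phi(I_m) = 0$.
\end{prop}

\begin{proof}
Consider the bilinear map on $\prod_{k \leq m} E^0(B\Sigma_k)$ given by
\[
(v,w) \longmapsto \sum_{0<i<m} \tr_{\Sigma_i \times \Sigma_{m-i}}^{\Sigma_m}(v_i \boxtimes w_{m-i}).
\]
Its values span $I_m$. By Corollary \ref{cor:localring}, the coefficients of the series $(P_k(x))_{k \leq m}$ span the product. Take $x$ and $y$ to be pulled back from different factors of a product of tori. Then \eqref{eq:sum} shows that the coefficients of $P_m(x+y) - P_m(x) - P_m(y)$ span $I_m$.
\end{proof}

\begin{remark} \label{rem:strickland}
By Lemma \ref{lem:continuity}, an operation $N$ over $R$ that is both additive and multiplicative is the same as a ring map $\alpha \colon E^0 \to R$ together with a homomorphism $f \colon \G_R \to \alpha^*\G$. Here $\alpha$ is the effect of $N$ on scalars and $f(t) = N(t)$. Such an operation reduces to $x \mapsto x^m$ exactly when $m = p^k$ and $(\alpha,f)$ deforms the $k$th iterate of Frobenius. By Lubin--Tate theory, taking kernels identifies these pairs with subgroups of order $p^k$ in $\G_R$ \cite{Str97}.

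So Theorem \ref{thm:moduli} and Proposition \ref{prop:additive} recover Strickland's identification of $E^0(B\Sigma_{p^k})/I_{p^k}$, which was not used above. Another proof of that identification was given by Schlank and Stapleton \cite{SS15}.
\end{remark}

A \emph{power operation of weight $m$} is a natural transformation $E^0(X) \to E^0(X)$ of the form $\lambda P_m$, where $\lambda \colon E^0(B\Sigma_m) \to E^0$ is $E^0$-linear.

\begin{theorem} \label{thm:homogeneous}
A natural transformation of sets $\theta \colon E^0(X) \to E^0(X)$ is a power operation of weight $m$ if and only if, for every $s \geq 1$, there is a power $q$ of $p$ such that
\[
\theta(y^q x) \equiv y^{mq}\,\theta(x) \pmod{\fm^s}
\]
for all tori $T$ and all $x,y \in E^0(BT)$. In this case every sufficiently large power $q$ has this property.
\end{theorem}

\begin{proof}
Let $\fn$ be the maximal ideal of $E^0(B\Sigma_m)$. We have $P_m(y) \equiv y^m$ modulo $\fn$, and $p \in \fn$. So $P_m(y)^{p^r} \equiv y^{mp^r}$ modulo $\fn^{r+1}$. For large $r$, this ideal is contained in $\fm^s E^0(B\Sigma_m)$. Multiplying by $P_m(x)$ and applying $\lambda$ shows that power operations satisfy the congruences.

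Conversely, suppose that $\theta$ satisfies them. By Remark \ref{rem:spaces}, we may regard $\theta$ as a linear map $\cH \to E^0$. Given $\fa$, choose $s$ with $\fm^s \subseteq \fa$, and choose $q$ accordingly. Let $J \subseteq \cH$ be the ideal generated by $\fa$ and the coefficients of all of the series $[y]^q - y^{mq}$. Taking $x$ and $y$ from different factors of a product of tori shows that $\theta(J) \subseteq \fa$.

Let $\fp$ be a prime containing $J$. The domain $\cH/\fp$ has characteristic $p$, so $([y]-y^m)^q = 0$ over it. Thus $[y] = y^m$ over $\cH/\fp$ for all $y$, which means that $\fp = \fn_m$. Hence every element outside $\fn_m$ is invertible in $\cH/J$.

By Corollary \ref{cor:localring}, the map $\cH \to \cH/J$ now factors through $E^0(B\Sigma_m)/\fa$. So $\theta$ carries the kernel of the surjection $\cH \to E^0(B\Sigma_m)$ into $\fa$. As $\fa$ is arbitrary, $\theta$ vanishes on this kernel, and $\theta = \lambda P_m$ for some $\lambda$.
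\end{proof}

Our last result shows that, when $\kappa$ is large, the scalars already suffice to span $E^0(B\Sigma_m)$. It is closely related to the cofreeness of the Lubin--Tate ring \cite{BSY22, Rez26}, which we do not use.

\begin{theorem} \label{thm:lattice}
Assume that $|\kappa| > m$. Then $E^0(B\Sigma_m)$ is spanned over $E^0$ by the elements $P_m(a)$ with $a \in E^0$. Consequently, the image of $\eta_m \colon E^0(B\Sigma_m) \to \PD(E)(m)$ is spanned by the coefficients of $z^m$ in the series
\[
\exp\Big(\sum_{k \geq 1} (P_k/I_k)(a)z^k\Big), \qquad a \in E^0.
\]
\end{theorem}

\begin{proof}
The second claim follows from the first and the relation \eqref{eq:exp} of \cite{MRS26}. For the first, give $Q = \prod_{k \leq m} E^0(B\Sigma_k)$ the transfer product, truncated above weight $m$. By \eqref{eq:sum}, the span of the elements $(P_k(a))_{k \leq m}$ is a subalgebra of $Q$. The ideal $Q_+$ of positive weight is nilpotent, so it suffices to show that the images of these elements span
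\[
Q_+/Q_+^2 = \prod_{p^j \leq m} E^0(B\Sigma_{p^j})/I_{p^j}.
\]
Let $\Lambda_j$ be the reduction modulo $\fm$ of the factor indexed by $j$. By Nakayama's lemma, we must show that the $\kappa$-algebra map
\[
\kappa \otimes_{\Z} E^0 \longrightarrow \prod_{p^j \leq m} \Lambda_j
\]
induced by the additive power operations is surjective. Its composite with the residue map of $\Lambda_j$ sends $a$ to $\bar{a}^{p^j}$. These composites are distinct because $|\kappa| > m$. By the Chinese remainder theorem, we may treat each $\Lambda_j$ separately.

Suppose that the image in $\Lambda_j$ is a proper subalgebra. Then there is a surjective $\kappa$-algebra map $\phi \colon \Lambda_j \to \kappa[\epsilon]/(\epsilon^2)$ that carries this image into $\kappa$. Let $(\alpha,f)$ be the pair associated to $\phi P_{p^j}$ as in Remark \ref{rem:strickland}. We have $\alpha(a) = \bar{a}^{p^j}$ and $f(t) = t^{p^j} + \epsilon f_1(t)$ for some $f_1 \in \kappa\powser{t}$.

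The $p$-series of $\alpha^*\G$ has coefficients in $\kappa$, and its derivative is zero. Since $f$ is a homomorphism, it follows that $f([p](t))$ has coefficients in $\kappa$. Thus $f_1([p](t)) = 0$, and so $f_1 = 0$. The operation $\phi P_{p^j}$ is therefore $x \mapsto x^{p^j}$. By Theorem \ref{thm:moduli}, $\phi$ factors through $\kappa$, which is a contradiction.
\end{proof}

\section{Examples} \label{sec:examples}

In this section we illustrate the classification over the dual numbers and over $E^0$, and we extend it to wreath products.

\subsection{Height one} \label{sec:heightone}
Let $n=1$. Write $\psi$ for the additive power operation of weight $p$, and write $x^p = \psi(x) + p\theta(x)$. If $\tau$ is the class of the permutation representation, then comparing characters gives
\[
E^0(B\Sigma_p) = E^0[\tau]/(\tau^2 - p\tau) \qquad \text{and} \qquad P_p(x) = \psi(x) + \tau\theta(x).
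\]
Theorem \ref{thm:moduli} says that the deformations of $x \mapsto x^p$ over a test ring $R$ are exactly the operations $\psi + c\theta$ with $c \in R$ and $c^2 = pc$.

The solutions $c=0$ and $c=p$ are $\psi$ and the $p$th power map. They correspond to the two components of $\PD(E)(p)$. Over $\kappa[\epsilon]/(\epsilon^2)$ there is also the operation $x \mapsto x^p + \epsilon\theta(x)$. It is not a product of ring operations, since by Theorem \ref{thm:classification} and Proposition \ref{prop:additive} such a product would have $c=0$ or $c=p$.

\subsection{Multiplicative Hecke operators}
Let $D$ be the Drinfeld ring of infinite level structures on $\G$, with $p$ inverted. It is a domain \cite{Dri74}, and $\GL_n(\Z_p)$ acts on it with invariants $p^{-1}E^0$. By \cite[Theorem C]{HKR00}, the character map gives an equivariant isomorphism
\[
D \otimes_{E^0} E^0(B\Sigma_m) \cong \prod_{\omega} D,
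\]
where $\omega$ runs through the formal sums of finite subgroups of $(\Q_p/\Z_p)^n$ of total order $m$. Let $\chi_\omega \colon E^0(B\Sigma_m) \to D$ be the component at $\omega$. For a single subgroup $H$, the operation $\psi_H = \chi_H P_{|H|}$ is Ando's operation. Restricting to a Young subgroup shows that $\chi_\omega P_m = \prod_i \psi_{H_i}$ for $\omega = \sum_i H_i$.

Since $D$ is a domain, the $\chi_\omega$ are the only algebra maps $E^0(B\Sigma_m) \to D$. Since $E^0$ is normal, $\chi_\omega$ takes values in $E^0$ if and only if $\omega$ is fixed by $\GL_n(\Z_p)$. Two finite subgroups of $(\Q_p/\Z_p)^n$ lie in the same orbit if and only if they are isomorphic. So, for each finite abelian $p$-group $V$ of rank at most $n$, there is a multiplicative Hecke operator
\[
\Nm_V(x) = \prod_{H \cong V} \psi_H(x)
\]
with values in $E^0(-)$. Moreover, the operations $\phi P_m$ with $\phi \in \Alg(E^0(B\Sigma_m), E^0)$ are the products of these of total order $m$. Theorem \ref{thm:classification} and Remark \ref{rem:spaces} now give the following.

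\begin{cor} \label{cor:hecke}
Let $N \colon E^0(X) \to E^0(X)$ be a natural map of multiplicative monoids with $N(t) \neq 0$ in $E^0(\CP^\infty)$. There are unique natural numbers $e(g,V)$, almost all zero, such that
\[
N(x) = \prod_{g \in \cG} \prod_{V} \Nm_V(gx)^{e(g,V)}.
\]
Here $V$ runs through the isomorphism classes of finite abelian $p$-groups of rank at most $n$.
\end{cor}

\subsection{Wreath products}
Let $G$ be a finite group such that $E^*(BG)$ is even and free, and take $A = E^{BG}$. The spectrum $\Si_+BG$ is $K(n)$-locally dualizable, so $L_{K(n)}(E \otimes A) \simeq (L_{K(n)}(E \otimes E))^{BG}$. For a finite set $S$, the K\"unneth isomorphism gives
\[
\Phi(E^{S \times BG}) = \prod_{\nu \colon S \to \N,\ |\nu| = m} E^{B(G \wr \Sigma_\nu)}.
\]
As a module, $\Phi(M)$ depends only on the underlying module of $M$. So this product has even, finite free homotopy, and $\pi_0$ of each factor is local with residue field $\kappa$.

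The proofs in Section \ref{sec:symmetric} therefore apply with $E^{\cG/U \times BG}$ in place of $E^{\cG/U}$. They show that $E^0(B(G \wr \Sigma_m))$ corepresents, on test rings, the multiplicative operations
\[
N \colon E^0(BG \times BT) \longrightarrow R(T)
\]
for which $N(x)$ is congruent modulo $\fm_R$ to the $m$th power of the restriction of $x$ to $BT$.

\end{document}
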